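\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\minus}{\smallsetminus}

\title{Isolated hyperbolic manifolds of infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

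\begin{document}

\begin{abstract}
For every $n\ge4$ we construct a complete hyperbolic $n$-manifold $M$ of infinite volume which is isolated in the geometric topology: a complete hyperbolic manifold containing a good enough copy of a large ball of $M$ is isometric to $M$. It follows that neither the finite volume manifolds nor the geometrically finite ones are dense among hyperbolic $n$-manifolds, although both classes are dense in dimension three. The manifold $M$ covers a closed manifold. Its fundamental group is finitely generated, is not a lattice, and has an open conjugacy class in the Chabauty space of $\operatorname{Isom}(\HH^n)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gh$ be the isometry group of hyperbolic space $\HH^n$, let $G$ be its identity component and let $\g$ be its Lie algebra. The closed subgroups of $\Gh$ form a compact metrizable space $\Sub(\Gh)$ under the Chabauty topology. Here $\Delta_k\to\Gamma$ means that every element of $\Gamma$ is the limit of a sequence $\delta_k\in\Delta_k$, and that every accumulation point of such a sequence lies in $\Gamma$. Torsion-free discrete subgroups correspond to complete hyperbolic manifolds with a base frame, and on these the topology is known as the \emph{geometric topology}. Two manifolds are close when large balls around their base points are almost isometric \cite[Chapter E]{BP}.

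A basic problem about this space is to decide whether its well understood points are dense. Is every hyperbolic manifold a limit of manifolds of finite volume, or at least of geometrically finite ones? In dimension three both answers are positive. Geometrically finite manifolds are dense as a consequence of the density theorem for Kleinian groups \cite{NS,Oh}. Zevenbergen \cite{Ze} used this to show that the framed $3$-manifolds of infinite volume form a connected space. By a theorem of Brooks \cite{Br}, a geometrically finite group has arbitrarily small deformations contained in lattices, and subgroup separability then makes it a limit of lattices. In higher dimensions both questions appear to have been open. The strongest conceivable obstruction to density is the following.

\begin{definition}
A discrete subgroup $\Gamma<\Gh$, or the quotient $\HH^n/\Gamma$, is \emph{isolated} if the conjugacy class of $\Gamma$ is open in $\Sub(\Gh)$.
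\end{definition}

This property is also called Chabauty local rigidity. It holds for locally rigid lattices, see \cite[Proposition 1.9]{Ge} and \cite{GL}. In dimension three, by the results just quoted, an isolated manifold has finite volume. We show that this fails in all higher dimensions.

\begin{theorem}[Main theorem]\label{thm:main}
For every $n\ge4$ there are a torsion-free cocompact lattice $\Lambda<G$ and a finitely generated subgroup $\Gamma<\Lambda$ of infinite index such that $\Gamma$ is isolated. The limit set of $\Gamma$ is the whole sphere at infinity.
\end{theorem}

A geometrically finite group whose limit set is the whole sphere is a lattice. So $\Gamma$ is geometrically infinite, and both density questions have a negative answer.

\begin{corollary}\label{cor:density}
For every $n\ge4$ there is a complete hyperbolic $n$-manifold, with finitely generated fundamental group, which is not a geometric limit of geometrically finite hyperbolic manifolds or orbifolds. In particular it is not a limit of manifolds or orbifolds of finite volume.
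\end{corollary}

There are three ways in which a subgroup $\Gamma<\Lambda$ might be approximated: by deformations, by larger subgroups of $\Lambda$, and by larger discrete groups that leave $\Lambda$. The following two theorems deal with the first and the last.

\begin{definition}
A torsion-free discrete group $R<G$ is \emph{bordered} if it is the holonomy group of a compact hyperbolic $n$-manifold with non-empty totally geodesic boundary. For a finitely generated group $A$, a class $\chi\in\Hom(A,\Q)$ is \emph{fibered} if $\chi\ne0$ and $\ker\chi$ is finitely generated.
\end{definition}

\begin{theorem}\label{thm:rigid}
For every $n\ge4$ there is a bordered group $R_1$ with the following property. If $R\le R_1$ has finite index, then $H^1(\ker\chi,\g)=0$ for all fibered classes $\chi$ outside a finite union of hyperplanes of $\Hom(R,\Q)$.
\end{theorem}

\begin{theorem}\label{thm:over}
Let $K$ be an infinite normal subgroup of a lattice $\Lambda<G$. There is a number $d$ such that $[\Delta:\Delta\cap\Lambda]\le d$ for every discrete group $\Delta<\Gh$ containing $K$.
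\end{theorem}

The manifold of Theorem \ref{thm:main} is glued from at most four infinite cyclic covers provided by Theorem \ref{thm:rigid}. We arrange for their periods to be incompatible. This makes $\Gamma$ an isolated subgroup of the countable group $\Lambda$ in the sense of Glasner, Kitroser and Melleray \cite[\S2.3]{GKM}: finitely many membership and non-membership conditions single it out.

\begin{remark}
Incompatible periods were used to produce non-separable subgroups by Rubinstein and Wang \cite{RW} in graph manifolds, and by Sun \cite{Su} in arithmetic hyperbolic manifolds of dimension at least four. Our gluing adapts their idea. Non-separability shows that a subgroup is not a limit of finite index subgroups of one given lattice, whereas Corollary \ref{cor:density} concerns all lattices at once. The closest precedent for Theorem \ref{thm:rigid} is the work of Battista \cite{Ba}, who verified by computer that certain infinite cyclic covers in dimensions four and five are infinitesimally rigid. Theorem \ref{thm:over} is a short consequence of a theorem of Benoist and Quint \cite{BQ}.
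\end{remark}

Section \ref{sec:prelim} collects the facts we need about arithmetic groups and twisted cohomology. Section \ref{sec:120} contains a computation in the reflection group of the $120$-cell. This starts an induction on the dimension, which is carried out in Section \ref{sec:rigid} and gives Theorem \ref{thm:rigid}. Theorem \ref{thm:over} is proved in Section \ref{sec:over} and the main theorem in Section \ref{sec:main}. From now on $n\ge4$.

\section{Characters and families of subgroups}\label{sec:prelim}

\subsection{Arithmetic and bordered groups}
Put $\tau=(1+\sqrt5)/2$ and model $\HH^n$ on the form
\[ f_n=-\tau x_0^2+x_1^2+\dots+x_n^2 .\]
Then $L_n=G\cap O(f_n,\Z[\tau])$ is a cocompact lattice. By Bergeron, Haglund and Wise \cite{BHW}, it has a torsion-free subgroup $L_n^0$ of finite index which embeds in a right-angled Coxeter group and virtually retracts onto its convex cocompact subgroups. Consequently, if $B\le A\le L_n^0$ and $B$ is convex cocompact, then $B$ is a retract of a finite index subgroup of $A$.

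\begin{lemma}\label{lem:extend}
Let $B_1,\dots,B_m$ be convex cocompact subgroups of a group $A\le L^0_n$. There is a normal subgroup $A'$ of finite index in $A$ such that, for every $i$ and every $\varphi\in\Hom(B_i,\Q)$, the restriction of $\varphi$ to $B_i\cap A'$ extends to $A'$.
\end{lemma}
\begin{proof}
For each $i$ choose a finite index subgroup of $A$ retracting onto $B_i$, and take the normal core of their intersection.
\end{proof}

A bordered group acts cocompactly on a closed convex set with non-empty interior, bounded by disjoint hyperplanes. The group and the stabilizers of these hyperplanes are convex cocompact. Finite index subgroups of bordered groups are bordered.

\begin{theorem}[Kerckhoff--Storm \cite{KS}]\label{thm:KS}
If $n\ge4$ and $R$ is bordered, then $H^1(R,\g)=0$.
\end{theorem}

\begin{lemma}\label{lem:fiber}
Every bordered subgroup $R\le L_n^0$ has a finite index subgroup admitting a fibered class.
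\end{lemma}
\begin{proof}
Let $X$ be the compact manifold and $DX$ its double. Closed hyperbolic manifolds of dimension at least three have vanishing first $L^2$-Betti number \cite[Chapter 1]{Lu}. All inclusions involved are $\pi_1$-injective, so the Mayer--Vietoris sequence gives
\[ 2b_1^{(2)}(X)\le b_1^{(2)}(DX)+b_1^{(2)}(\partial X)=0. \]
Being a subgroup of a right-angled Coxeter group, $R$ is virtually RFRS \cite{Ag}. By Kielak's theorem \cite{Ki}, an infinite, finitely generated, virtually RFRS group with $b_1^{(2)}=0$ virtually admits a fibered class.
\end{proof}

\subsection{Depth}
Let $A$ be a finitely presented group and $V$ a finite dimensional complex representation of $A$. The set
\[ J(A,V)=\{\lambda\in\Hom(A,\C^*)\mid H^0(A,V\otimes\lambda)\ne0\ \text{ or }\ H^1(A,V\otimes\lambda)\ne0\} \]
is Zariski closed, since it is given by rank conditions on the cochain complex of a presentation. A subspace $E\subseteq\Hom(A,\Q)$ determines an algebraic torus of dimension $\dim E$,
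\[ \T(E)=\{\exp\circ z\mid z\in E\otimes\C\}\subseteq\Hom(A,\C^*). \]
For $B\le A$ we write $E|_B$ for the space of restrictions to $B$. The map $\T(E)\to\T(E|_B)$ is a surjective homomorphism of tori, so taking preimages under it preserves codimension.

\begin{definition}
The space $E$ has \emph{depth at least $d$} if, for every $V$, the set $J(A,V)\cap\T(E)$ has codimension at least $d$ in $\T(E)$. The group $A$ is \emph{deep} if it has a finite index subgroup $A'$ such that $\Hom(A',\Q)$ has depth at least $2$.
\end{definition}

\begin{lemma}\label{lem:depth}
Let $A$ and $E$ be as above.
\begin{enumerate}
\item\label{d:up} If $E$ has depth at least $d$, so does every subspace $E'\supseteq E$.
\item\label{d:fi} If $B$ has finite index in $A$, then $E$ has depth at least $d$ if and only if $E|_B$ does.
\item\label{d:fib} If $E$ contains a fibered class, then it has depth at least $1$.
\item\label{d:inv} For any $B\le A$ and any $V$, the set of $\lambda\in\T(E)$ with $(V\otimes\lambda)^B\neq0$ is closed of codimension at least $\dim E|_B$.
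\end{enumerate}
\end{lemma}
\begin{proof}
For $\theta\in\T(E')$, the coset $\theta\T(E)$ meets $J(A,V)$ in a translate of $J(A,V\otimes\theta)\cap\T(E)$. So it does so in codimension at least $d$, which gives (\ref{d:up}).

In (\ref{d:fi}), one implication follows from Shapiro's lemma $H^i(B,V\otimes\lambda)=H^i(A,(\operatorname{Ind}_B^AV)\otimes\lambda)$. The other holds because restriction to a finite index subgroup is injective on cohomology in characteristic zero.

For (\ref{d:fib}) we may assume by (\ref{d:up}) that $E=\Q\chi$, where $\chi:A\to\Z$ is onto with finitely generated kernel $N$. The spaces $H^0(N,V)$ and $H^1(N,V)$ are finite dimensional. By the Wang sequence, $\xi^\chi\in J(A,V)$ only if $\xi^{-1}$ is an eigenvalue of the generator of $A/N$ on one of them. This leaves finitely many $\xi\in\C^*$.

Finally, only finitely many characters of $B$ have an eigenvector in $V$. So the set in (\ref{d:inv}) is the preimage of a finite subset of $\T(E|_B)$.
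\end{proof}

By (\ref{d:up}) and (\ref{d:fi}), if $\Hom(A,\Q)$ has depth at least $2$ then the same is true for all finite index subgroups of $A$. Hence being deep is an invariant of abstract commensurability.

\subsection{Connected families}
A \emph{connected family} in a group $A$ consists of a connected graph with at least one edge, an action of $A$ on this graph, and a subgroup $A_x\le A$ for each vertex $x$, such that $A_{ax}=aA_xa^{-1}$. It is \emph{cofinite} if there are finitely many orbits of vertices and edges, and $A$ and all the $A_x$ are finitely presented.

\begin{lemma}[Gluing lemma]\label{lem:glue}
Let $(A_x)$ be a connected family in $A$ and let $U$ be an $A$-module. Suppose that $H^1(A_x,U)=0$ for every vertex $x$ and $U^{A_x\cap A_y}=0$ for every edge $xy$. Then $H^0(A,U)=H^1(A,U)=0$.
\end{lemma}
\begin{proof}
Clearly $U^{A_x}=0$ for all $x$, so $U^A=0$. Let $c:A\to U$ be a cocycle. On $A_x$ it has the form $b\mapsto bu_x-u_x$. If $xy$ is an edge then $u_x-u_y$ is fixed by $A_x\cap A_y$, so $u_x=u_y$. After subtracting a coboundary we may therefore assume that $c$ vanishes on every $A_x$. For $a\in A$ and $b\in A_x$ we then have
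\[ bc(a)=c(ba)=c(a\cdot a^{-1}ba)=c(a). \]
Thus $c(a)\in U^{A_x}=0$.
\end{proof}

For a cofinite family the lemma says that
\begin{equation}\label{eq:union}
J(A,V)\subseteq\bigcup_x\{\lambda\mid\lambda|_{A_x}\in J(A_x,V)\}\ \cup\ \bigcup_{xy}\{\lambda\mid(V\otimes\lambda)^{A_x\cap A_y}\ne0\}.
\end{equation}
Each set on the right depends only on the orbit of the vertex or edge, so the union is finite. Together with Lemma \ref{lem:depth}(\ref{d:inv}) this gives:

\begin{corollary}\label{cor:glue}
Let $(A_x)$ be a cofinite connected family in $A$. If $E|_{A_x}$ has depth at least $d$ for every vertex, and $\dim E|_{A_x\cap A_y}\ge d$ for every edge, then $E$ has depth at least $d$.
\end{corollary}

\section{The right-angled 120-cell}\label{sec:120}

Let $W$ be the group generated by the set $\mathcal V$ of reflections in the facets of the compact right-angled $120$-cell in $\HH^4$. After a conjugation, $W$ is commensurable with $L_4$ \cite[\S3]{ALR}. Call two distinct generators adjacent if they commute. The resulting graph on $\mathcal V$ is the $1$-skeleton of the $600$-cell, and the set $\lk(u)$ of neighbours of any vertex $u$ spans an icosahedron.

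Let $W'$ be the kernel of the abelianization $W\to(\Z/2)^{\mathcal V}$. It is torsion-free and preserves orientation. For $S\subseteq\mathcal V$ put $W_S=\langle S\rangle$ and $W_S'=W_S\cap W'$. If $S=\mathcal V\minus\{v\}$ then $W'_S$ is bordered. Indeed the $W_S$-translates of the $120$-cell fill a convex set bounded by translates of the hyperplane of $v$, and these translates are pairwise disjoint. The goal of this section is the following.

\begin{proposition}\label{prop:120}
If $|\mathcal V\minus S|\le1$, then $W_S'$ is deep.
\end{proposition}

\subsection{Wall classes}
Fix $s\in\mathcal V$. Let $a:(\Z/2)^{\mathcal V}\to\Q$ satisfy $a(x+s)=-a(x)$, and $a(x+t)=a(x)$ for all $t\in\lk(s)$. For a word in the generators put
\[ \varphi_a(s_1\cdots s_m)=\sum_{i\,:\,s_i=s}a(s_1+\dots+s_{i-1}). \]
This value is unchanged by the defining relations of $W$, and $\varphi_a$ is a homomorphism on $W'$. Let $E_s\subseteq\Hom(W',\Q)$ be the space of these homomorphisms, and let $E=\sum_sE_s$.

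Conjugation by an element of $W$ replaces $a$ by a translate, so each $E_s$ is $W$-invariant. If $s\notin S$, then $E_s$ vanishes on $W_S'$ and hence on all its conjugates. If $s,t$ are distinct and not adjacent, then $a(x)=(-1)^{x_s+x_t}$ gives $\varphi_a(stst)=2$. So $E$ is non-zero on every conjugate of $(st)^2$.

Call $S\subseteq\mathcal V$ \emph{good} if $E|_{W_S'}$ has depth at least $1$.

\begin{lemma}\label{lem:ico}
For every $u\in\mathcal V$ the set $\lk(u)$ is good.
\end{lemma}
\begin{proof}
We use the criterion of Jankiewicz, Norin and Wise \cite[Theorem 4.3]{JNW}, which rests on Bestvina--Brady Morse theory. Let $I$ be a finite graph, and identify its vertex subsets with elements of $(\Z/2)^I$. For each vertex $s$, let $m_s$ be a subset containing $s$ and none of its neighbours. Suppose that for some $\sigma\subseteq I$ every member of $\sigma+\langle m_s\mid s\in I\rangle$, as well as its complement, spans a non-empty connected subgraph. Put $a_s(x)=1$ if $s\in\sigma+\sum_{t\in I}x_tm_t$, and $a_s(x)=-1$ otherwise. The criterion says that $\sum_{s\in I}\varphi_{a_s}$ is then a fibered class on the commutator subgroup of the right-angled Coxeter group of $I$.

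For $I=\lk(u)$ this class belongs to $E|_{W_I'}$. By Lemma \ref{lem:depth}(\ref{d:fib}) it suffices to exhibit such data on the icosahedron. Many examples of this kind appear in \cite{JNW}; here is one that is quick to check.

Label the vertices by triples $(i,p,q)\in\Z/3\times\Z/2\times\Z/2$. The triple stands for the point of $\R^3$ whose coordinates number $i,i+1,i+2$ are $(-1)^p,(-1)^q\tau,0$. The edges are
\[ (i,0,q)\sim(i,1,q),\qquad (i,p,q)\sim(i+1,q,r). \]
Three functions $h_i:\Z/2\to\Z/2$ determine the set $\sigma_h=\{(i,p,h_i(p))\}$, whose complement is $\sigma_{h+1}$. Each vertex of $\sigma_h$ with first entry $i$ has a neighbour in $\sigma_h$ with first entry $i+1$. If some $h_i$ is constant, then the two vertices with first entry $i$ are adjacent. In that case $\sigma_h$ is connected, and so is its complement.

Take $\sigma=\sigma_0$ and
\[ m_{(i,p,q)}=\{(i,p,0),\ (i,p,1),\ (i+1,q+1,0),\ (i+1,q+1,1)\}. \]
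This set contains $(i,p,q)$ and none of its neighbours. Adding it to $\sigma_h$ changes exactly two of the six values $h_j(r)$. So throughout $\sigma+\langle m_s\rangle$ the number of non-constant $h_j$ is even, and at least one $h_j$ is constant.
\end{proof}

\subsection{Enlarging good sets}

\begin{lemma}\label{lem:grow}
\begin{enumerate}
\item\label{g:union} If $S_1,S_2$ are good and $S_1\cap S_2$ contains two non-adjacent vertices, then $S_1\cup S_2$ is good.
\item\label{g:add} If $S$ is good and $s\notin S$ has at least four neighbours in $S$, then $S\cup\{s\}$ is good.
\end{enumerate}
\end{lemma}
\begin{proof}
For (\ref{g:union}), take the graph whose vertices are the cosets $wW_{S_i}$ with $w\in W_{S_1\cup S_2}$, and join $wW_{S_1}$ to $wW_{S_2}$. The groups $wW_{S_i}'w^{-1}$ form a cofinite connected family in $W'_{S_1\cup S_2}$. Let $t,t'$ be the two given vertices.

For (\ref{g:add}), take the cosets $wW_S$ with $w\in W_{S\cup\{s\}}$, join $wW_S$ to $wsW_S$, and use the groups $wW_S'w^{-1}$. The icosahedron has no four pairwise adjacent vertices, so $s$ has two non-adjacent neighbours $t,t'\in S$.

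In both cases adjacent groups share a conjugate of $(tt')^2$, on which $E$ is non-zero. Since $E$ is $W$-invariant, Corollary \ref{cor:glue} applies with $d=1$.
\end{proof}

\begin{lemma}\label{lem:two}
If $D\subseteq\mathcal V$ and $|D|\le2$, then $\mathcal V\minus D$ is good.
\end{lemma}
\begin{proof}
View the vertices of the $600$-cell as unit vectors in $\R^4$. They are the permutations of $(\pm1,0,0,0)$, the vectors $\frac12(\pm1,\pm1,\pm1,\pm1)$, and the even permutations of $\frac12(\pm\tau,\pm1,\pm\tau^{-1},0)$. Two are adjacent when their inner product is $\tau/2$. The following facts can be read off at $u=(1,0,0,0)$, and hold at every vertex $u$ by symmetry.
\begin{itemize}
\item The set $P_u=\{x\mid\langle x,u\rangle>0\}$ has $45$ elements, and is the union of the sets $\lk(u')$ for $u'\in\{u\}\cup\lk(u)$.
\item Each vertex orthogonal to $u$ has four neighbours in $P_u$.
\item The neighbours of $u$ fall into six pairs $y,y'$ with $y+y'=\tau u$.
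\end{itemize}
Since $2\cdot45<120$, we can choose $u$ with $P_u\cap D=\emptyset$. For $u'\in\lk(u)$ the set $\lk(u)\cap\lk(u')$ is a pentagon. So $P_u$ is good by Lemmas \ref{lem:ico} and \ref{lem:grow}(\ref{g:union}).

Now add the remaining vertices $x\notin D$ one at a time, in order of decreasing height $\langle x,u\rangle$. A vertex of height zero has four neighbours in $P_u$. If $x$ has negative height then, because $\tau<2$, each of its six pairs of neighbours contains a vertex strictly higher than $x$. At least four of these lie outside $D$ and are already present. So Lemma \ref{lem:grow}(\ref{g:add}) applies at every step.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:120}]
Restrict $E$ and the $E_s$ to $W_S'$, keeping the same notation. We show that $E$ has depth at least $2$. Fix $V$. By Lemma \ref{lem:two}, $J=J(W_S',V)\cap\T(E)$ is a proper closed subset of $\T(E)$. Suppose it contains an irreducible hypersurface $Z$.

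Let $s\in S$. The set $S\minus\{s\}$ is good by Lemma \ref{lem:two}. Apply \eqref{eq:union} to the family of conjugates of $W'_{S\minus\{s\}}$ from the proof of Lemma \ref{lem:grow}(\ref{g:add}). This places $J$ in a finite union of proper closed subsets of $\T(E)$. Each of them is invariant under $\T(E_s)$, because the characters in $\T(E_s)$ are trivial on all members of the family. The hypersurface $Z$ is an irreducible component of one of these subsets. As $\T(E_s)$ is connected, it preserves $Z$.

The tori $\T(E_s)$, $s\in S$, generate $\T(E)$. So $Z$ is invariant under all of $\T(E)$, which is absurd.
\end{proof}

\section{Rigid kernels}\label{sec:rigid}

We first extend Proposition \ref{prop:120} to all dimensions, and then deduce Theorem \ref{thm:rigid}.

\begin{proposition}\label{prop:deep}
For every $n\ge4$ the lattice $L_n$ is deep, and $L_n^0$ contains a deep bordered group.
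\end{proposition}
\begin{proof}
For $n=4$ this follows from Proposition \ref{prop:120}. Let $n\ge5$ and assume that $L_{n-1}$ is deep. Let $H$ be the hyperplane $x_n=0$. Intersecting $L_n^0$ with a congruence subgroup, we find a finite index subgroup $A$ such that $H$ projects to an embedded two-sided hypersurface of $\HH^n/A$ \cite{Mi}.

\emph{The lattice.} Let $a_1,\dots,a_m$ generate $A$. The points of $G$ over $\Q(\sqrt5)$ are dense, so for each $i$ there is such a point $g_i$ for which $g_iH$ crosses both $H$ and $a_iH$ transversally. Consider the graph whose vertices are the $A$-translates of $H$ and of the $g_iH$, and whose edges are the $A$-translates of the pairs $\{H,g_iH\}$ and $\{g_iH,a_iH\}$. It is connected and has finitely many orbits of vertices and edges.

The stabilizer in $A$ of a vertex is convex cocompact and abstractly commensurable with $L_{n-1}$, so it is deep. The stabilizers of two adjacent vertices intersect in an arithmetic group acting cocompactly on a subspace of dimension $n-2$. This intersection contains a convex cocompact free group of rank two.

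For each orbit of vertices choose a finite index subgroup $B$ of one stabilizer such that $\Hom(B,\Q)$ has depth at least $2$. For each orbit of edges choose one free group as above. Apply Lemma \ref{lem:extend} to these finitely many subgroups. Let $A'$ be the resulting normal subgroup, and put $E=\Hom(A',\Q)$, which is invariant under conjugation by $A$. By Lemma \ref{lem:depth}(\ref{d:up}) and (\ref{d:fi}), the restriction of $E$ to every vertex stabilizer of $A'$ has depth at least $2$. Its restriction to the intersection of two adjacent stabilizers has dimension at least $2$. By Corollary \ref{cor:glue}, $E$ has depth at least $2$. So $L_n$ is deep.

\emph{The bordered group.} Let $C$ be the closure of a component of $\HH^n\minus AH$, and let $R$ be its stabilizer in $A'$. This group is bordered. Let $V$ be a representation of $R$. Choose a finite index subgroup $A''\le A'$ retracting onto $R$, and extend $V$ to $A''$ using the retraction. The group $A''$ acts on the tree dual to the hyperplanes $AH$, with finite quotient graph, and $R$ is a vertex stabilizer. For $\lambda\in\T(E)$ we have the exact Mayer--Vietoris sequence
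\[ H^1(A'',V\otimes\lambda)\to\bigoplus_vH^1(A''_v,V\otimes\lambda)\to\bigoplus_eH^1(A''_e,V\otimes\lambda), \]
where $v$ and $e$ run over the vertices and edges of the quotient graph.

By the first part of the proof and Lemma \ref{lem:depth}(\ref{d:fi}), the restrictions of $E$ to $A''$ and to each $A''_e$ have depth at least $2$. So for $\lambda$ outside a closed set of codimension at least $2$, the outer terms vanish and no $A''_e$ has a non-zero invariant vector. For these $\lambda$ we get $H^0(R,V\otimes\lambda)=H^1(R,V\otimes\lambda)=0$. Hence $E|_R$ has depth at least $2$, and $R$ is deep.
\end{proof}

Codimension two is useful because of the following result. It was conjectured by Schinzel and proved by Bombieri and Zannier. The version below is contained in \cite{BMZ}; see also \cite[Theorem 2.2]{ASZ}.

\begin{theorem}\label{thm:BZ}
Let $P,Q\in\overline{\Q}[z_1,\dots,z_r]$ be coprime. There is a finite set $\mathcal B\subseteq\Z^r\minus\{0\}$ with the following property. If $a\in\Z^r$, if $\xi\in\C^*$ is not a root of unity, and if $P$ and $Q$ both vanish at $(\xi^{a_1},\dots,\xi^{a_r})$, then $a$ is orthogonal to some $b\in\mathcal B$.
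\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By Proposition \ref{prop:deep} there is a bordered group $R_1\le L_n^0$ such that $\Hom(R,\Q)$ has depth at least $2$ for every finite index subgroup $R\le R_1$. Fix such an $R$. Identify $\Hom(R,\Z)$ with $\Z^r$ and the associated torus with $(\C^*)^r$. The set $J=J(R,\g_\C)\cap(\C^*)^r$ has codimension at least $2$. It is defined over $\overline\Q$, because $R$ has algebraic entries. So $J$ is contained in the common zero set of two coprime polynomials over $\overline\Q$. Let $\mathcal B$ be given by Theorem \ref{thm:BZ}.

Let $\chi$ be fibered, scaled to map onto $\Z$, and suppose that $N=\ker\chi$ has $H^1(N,\g)\ne0$. The space $H^1(N,\g_\C)$ is finite dimensional, so $R/N$ has an eigenvector in it. Hence $H^1(N,\g_\C\otimes\xi^\chi)^{R/N}\ne0$ for some $\xi\in\C^*$. By the Wang sequence, $H^1(R,\g_\C\otimes\xi^\chi)\ne0$.

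If $\xi$ were a root of unity, this last space would inject into $H^1(\ker\xi^\chi,\g_\C)$, which is zero by Theorem \ref{thm:KS}. So $\xi$ is not a root of unity. Since $\xi^\chi\in J$, the class $\chi$ lies in one of the hyperplanes $b^\perp$ with $b\in\mathcal B$.
\end{proof}

\section{Discrete groups containing a normal subgroup}\label{sec:over}

\begin{proof}[Proof of Theorem \ref{thm:over}]
The Lie algebra $\g$ is simple, so $K$ is Zariski dense by the Borel density theorem. Choose $k_1,\dots,k_m\in K$ such that the operators $\Ad k_i$ have the same linear span as $\Ad G$. For every non-zero $x\in\g$, the vectors $\Ad(k_i)x$ then span $\g$.

By the Zassenhaus lemma \cite[Chapter VIII]{Ra}, there is a neighbourhood $\Omega$ of $0$ in $\g$ such that, for every discrete $\Delta$, the set $\{x\in\Omega\mid\exp x\in\Delta\}$ generates a nilpotent subalgebra. Put $\Omega'=\bigcap_i\Ad(k_i)^{-1}\Omega$. Suppose that $\Delta\supseteq K$ is discrete and $\exp x\in\Delta$ with $x\in\Omega'$. Then the vectors $\Ad(k_i)x$ lie in a nilpotent subalgebra, so $x=0$. Thus every discrete group containing $K$ meets $\exp\Omega'$ trivially.

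Now consider
\[ Z=\{h\in G\mid\langle K,hKh^{-1}\rangle\text{ is discrete}\}. \]
Since $K$ is normal in $\Lambda$, we have $\Lambda Z\Lambda=Z$. If $h\in Z$ is close enough to the identity, the elements $k_i^{-1}hk_ih^{-1}$ lie in $\exp\Omega'$ and are therefore trivial. Then $\Ad h$ commutes with $\Ad G$, so $h=1$. In particular $Z$ is not dense in $G$, and $Z/\Lambda$ is not dense in $G/\Lambda$.

Benoist and Quint \cite{BQ} proved that, for a lattice $\Lambda$ in a connected simple Lie group $G$, every infinite subset of $G/\Lambda$ invariant under a Zariski dense subgroup is dense. The set $Z/\Lambda$ is invariant under $\Lambda$, so it is finite.

Any discrete $\Delta\supseteq K$ satisfies $\Delta\cap G\subseteq Z$. Hence $[\Delta:\Delta\cap\Lambda]\le2|Z/\Lambda|$.
\end{proof}

\section{Isolated manifolds}\label{sec:main}

\subsection{Two classes with incompatible periods}
Let $R_1\le L_n^0$ be the group constructed in the proof of Theorem \ref{thm:rigid}, and let $C$ be the convex set, bounded by hyperplanes, on which it acts cocompactly.

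\begin{lemma}\label{lem:classes}
There are a finite index subgroup $R\le R_1$, two boundary hyperplanes $H_1,H_2$ of $C$ with stabilizers $\Sigma_1,\Sigma_2\le R$, fibered classes $\chi,\chi'\in\Hom(R,\Q)$ and a rational number $\rho>1$ such that:
\begin{enumerate}
\item\label{c:rigid} $N=\ker\chi$ and $N'=\ker\chi'$ satisfy $H^1(N,\g)=H^1(N',\g)=0$;
\item\label{c:bdry} $\chi$ and $\chi'$ are non-zero on the stabilizer of every boundary hyperplane of $C$;
\item\label{c:ratio} $\chi'=\chi$ on $\Sigma_1$, and $\chi'=\rho\chi$ on $\Sigma_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are finitely many $R_1$-orbits of boundary hyperplanes. Apply Lemma \ref{lem:extend} to an infinite cyclic subgroup of one stabilizer from each orbit, and then apply Lemma \ref{lem:fiber}. We obtain a finite index subgroup $R_2\le R_1$ which has a fibered class and which, for each boundary hyperplane, has a class that is non-zero on its stabilizer. Both properties pass to finite index subgroups.

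Take two distinct boundary hyperplanes $H_1,H_2$. They have a unique common perpendicular, so their stabilizers in $R_2$ intersect trivially. These stabilizers are quasiconvex and residually finite. By Gitik's combination theorem \cite{Gi}, they have finite index subgroups $B_1,B_2$ which generate a convex cocompact group isomorphic to $B_1*B_2$. Let $R\le R_2$ be a finite index subgroup retracting onto $B_1*B_2$. Any pair of classes on $B_1$ and $B_2$ extends to $R$. As $B_i$ has finite index in $\Sigma_i$, the restriction map
\begin{equation}\label{eq:onto}
\Hom(R,\Q)\to\Hom(\Sigma_1,\Q)\oplus\Hom(\Sigma_2,\Q)
\end{equation}
is onto.

The fibered classes form an open subset of $\Hom(R,\Q)$ \cite{BNS}, and this subset is non-empty. Remove from it the hyperplanes of Theorem \ref{thm:rigid}, and the finitely many proper subspaces of classes that vanish on a boundary stabilizer. A non-empty open set $\mathcal O$ remains. Pick $\chi\in\mathcal O$. By \eqref{eq:onto} there is a class $\psi$ which vanishes on $\Sigma_1$ and equals $\chi$ on $\Sigma_2$. For small rational $\varepsilon>0$ the class $\chi'=\chi+\varepsilon\psi$ lies in $\mathcal O$, and we take $\rho=1+\varepsilon$.
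\end{proof}

By (\ref{c:bdry}) and (\ref{c:ratio}), the classes $\chi$ and $\chi'$ are not proportional, and $H_1,H_2$ project to different boundary components $S_1,S_2$ of the compact manifold $X=C/R$.

\subsection{The construction}
By Lemma \ref{lem:classes}(\ref{c:bdry}), the infinite cyclic covers $C/N$ and $C/N'$ of $X$ have finitely many boundary components. By (\ref{c:ratio}) we have $N\cap\Sigma_i=N'\cap\Sigma_i$ for $i=1,2$, so $H_i/(N\cap\Sigma_i)$ is a boundary component of both. Glue the two covers along these two components, by the identity, and call the result $Y$. Let $M$ be the double of $Y$ along its remaining boundary, or $Y$ itself if no boundary remains.

Write the double of $X$ as $DX=X^+\cup X^-$. Map the pieces $C/N$ and $C/N'$ of $Y$ to $X^+$ and $X^-$ respectively, and map their mirror images to $X^-$ and $X^+$. This defines a connected covering $M\to DX$ of infinite degree. Write
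\[ DX=\HH^n/\Lambda,\qquad M=\HH^n/\Gamma,\qquad \Gamma<\Lambda<G. \]
Using the folding map $DX\to X$, we regard $\chi$ and $\chi'$ as homomorphisms on $\Lambda$.

The lifts of $X^+$ and $X^-$ tile $\HH^n$, and adjacent tiles meet along hyperplanes, which we call walls. Subscripts will denote stabilizers of tiles and walls. Each tile has a \emph{sign}, which is preserved by $\Lambda$. Adjacent tiles have opposite signs, so the stabilizer of a wall preserves both tiles containing it. For a tile $T$ put
\[ N(T)=\Lambda_T\cap\ker\chi,\qquad N'(T)=\Lambda_T\cap\ker\chi'. \]
The triple $(\Lambda_T,N(T),N'(T))$ is conjugate in $\Gh$ to $(R,N,N')$.

Each tile also has a \emph{type}, which is preserved by $\Gamma$. It is of the first type if it lies over a copy of $C/N$ in $M$, and then $\Gamma_T=N(T)$. Otherwise it is of the second type, and $\Gamma_T=N'(T)$. By construction, two tiles lie in the same $\Gamma$-orbit if and only if they have the same sign and the same type.

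\begin{lemma}\label{lem:basic}
The group $\Gamma$ is finitely generated, satisfies $H^1(\Gamma,\g)=0$, and contains an infinite normal subgroup $K$ of $\Lambda$.
\end{lemma}
\begin{proof}
The group $\Gamma$ acts on the tree dual to the tiling with finite quotient graph and finitely generated vertex groups. So it is finitely generated.

The groups $\Gamma_T$ form a connected family in $\Gamma$, and $H^1(\Gamma_T,\g)=0$ by Lemma \ref{lem:classes}(\ref{c:rigid}). For a wall $F$, the group $\Gamma_F$ contains the commutator subgroup of the lattice $\Lambda_F$, so it is Zariski dense in a copy of $SO^0(n-1,1)$. This group fixes no non-zero vector of $\g=\mathfrak{so}(n-1,1)\oplus\R^{n-1,1}$. Lemma \ref{lem:glue} gives $H^1(\Gamma,\g)=0$.

Finally, the infinite groups $N(T)\cap N'(T)$ all lie in $\Gamma$ and are permuted by $\Lambda$. Let $K$ be the group they generate.
\end{proof}

\begin{lemma}\label{lem:types}
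The group $\Theta$ of elements of $\Lambda$ preserving the type of every tile is equal to $\Gamma$.
\end{lemma}
\begin{proof}
Clearly $\Gamma\le\Theta$. Let $T$ be a tile over the piece $C/N$ of $Y$. Since $\Theta$ preserves signs and types, $\Theta=\Gamma\Theta_T$. It remains to show that $\Theta_T=\Gamma_T$.

For $i=1,2$, consider the walls of $T$ which lie over $S_i$ and separate tiles of different types. They form a single $\Gamma_T$-orbit, and this set of walls is preserved by $\Theta_T$. Let $F_i$ be one of them and let $T_i$ be the tile on its other side. Then $\Theta_T=\Gamma_T\Theta_{F_i}$. The same argument gives $\Theta_{T_i}=\Gamma_{T_i}\Theta_{F_i}$. Since $\chi$ vanishes on $\Gamma_T$ and $\chi'$ vanishes on $\Gamma_{T_i}$,
\[ \chi(\Theta_T)=\chi(\Theta_{F_i}),\qquad\chi'(\Theta_{T_i})=\chi'(\Theta_{F_i}). \]
The tiles $T_1$ and $T_2$ lie in one $\Gamma$-orbit, so $\Theta_{T_1}$ and $\Theta_{T_2}$ are conjugate. By Lemma \ref{lem:classes}(\ref{c:ratio}),
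\[ \chi(\Theta_T)=\chi'(\Theta_{T_1})=\chi'(\Theta_{T_2})=\rho\,\chi(\Theta_T). \]
The group $\chi(\Theta_T)$ is a cyclic subgroup of $\Q$, and $\rho>1$, so it is zero. Thus $\Theta_T\le N(T)=\Gamma_T$.
\end{proof}

\begin{corollary}\label{cor:test}
\begin{enumerate}
\item\label{t:finite} There is a finite set $\Phi\subseteq\Lambda\minus\Gamma$ which meets every subgroup of $\Lambda$ properly containing $\Gamma$.
\item\label{t:norm} If $\Gamma_0\le\Gamma$ has finite index, then its normalizer in $\Lambda$ is contained in $\Gamma$.
\end{enumerate}
\end{corollary}
\begin{proof}
Since $\chi$ and $\chi'$ are not proportional, $N(T)\cap N'(T)$ has infinite index in both $N(T)$ and $N'(T)$. Choose a representative $T$ of each of the finitely many $\Gamma$-orbits of tiles. For each of them, put into $\Phi$ an element of $N(T)\cup N'(T)$ that is not in $\Gamma_T$.

Let $\Gamma\lneq\Gamma'\le\Lambda$. By Lemma \ref{lem:types}, some $g\in\Gamma'$ takes a tile $T'$ to a tile $T$ of the other type. Multiplying $g$ by an element of $\Gamma$, we may assume that $T$ is one of the representatives. The groups $\Gamma_T$ and $g\Gamma_{T'}g^{-1}$ are $N(T)$ and $N'(T)$ in some order, and both lie in $\Gamma'$. This proves (\ref{t:finite}).

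If $g\in\Lambda$ normalizes $\Gamma_0$, then $g\Gamma_Tg^{-1}$ and $\Gamma_{gT}$ share the finite index subgroup $(\Gamma_0)_{gT}$. So $T$ and $gT$ have the same type, for every $T$, and $g\in\Gamma$ by Lemma \ref{lem:types}.
\end{proof}

\subsection{Proof of the main theorem}
The limit set of $\Gamma$ is the whole sphere, because $\Gamma$ contains the infinite normal subgroup $K$ of the lattice $\Lambda$. Let $\Delta_k\to\Gamma$ in $\Sub(\Gh)$. We must show that $\Delta_k$ is conjugate to $\Gamma$ for all large $k$. The first two steps follow the argument used for lattices in \cite[Proposition 1.9]{Ge}.

\emph{The groups $\Delta_k$ are uniformly discrete.} Choose a compact symmetric neighbourhood $U$ of the identity which contains no non-trivial subgroup and satisfies $U^2\cap\Gamma=\{1\}$. Every non-trivial element of $U$ has a power in the compact set $U^2\minus\operatorname{int}U$. This set misses $\Gamma$, so it misses $\Delta_k$ for large $k$. Hence $\Delta_k\cap U=\{1\}$ for large $k$.

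\emph{We may assume that $\Delta_k\supseteq\Gamma$.} Let $\gamma_1,\dots,\gamma_m$ generate $\Gamma$, and choose $\delta_{i,k}\in\Delta_k$ with $\delta_{i,k}\to\gamma_i$. We do not claim that $\Gamma$ is finitely presented. However, by Hilbert's basis theorem, finitely many of its relators already cut out $\Hom(\Gamma,G)$ inside $G^m$. For large $k$ these relators take values in $\Delta_k\cap U=\{1\}$ on the tuple $(\delta_{i,k})_i$. So $\gamma_i\mapsto\delta_{i,k}$ defines homomorphisms $\Gamma\to\Delta_k$ converging to the inclusion. Since $H^1(\Gamma,\g)=0$, Weil's theorem \cite{We} shows that for large $k$ they are conjugations by elements $g_k\to1$. Replace $\Delta_k$ by $g_k^{-1}\Delta_kg_k$. The new groups contain $\Gamma$ and still converge to it.

\emph{Only finitely many groups $\Delta_k$ occur.} For large $k$, the group $\Delta_k$ misses the finite set $\Phi$. So $\Delta_k\cap\Lambda=\Gamma$ by Corollary \ref{cor:test}(\ref{t:finite}), and $[\Delta_k:\Gamma]\le d$ by Theorem \ref{thm:over}. The normal core $\Gamma_k$ of $\Gamma$ in $\Delta_k$ has index at most $d!$ in $\Gamma$. As $\Gamma$ is finitely generated, there are finitely many possibilities for $\Gamma_k$.

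Let $\mathcal N_k\supseteq\Delta_k$ be the normalizer of $\Gamma_k$ in $\Gh$. It is a closed subgroup whose identity component centralizes the discrete, Zariski dense group $\Gamma_k$. So $\mathcal N_k$ is discrete. By Corollary \ref{cor:test}(\ref{t:norm}) we have $\mathcal N_k\cap\Lambda=\Gamma$, and Theorem \ref{thm:over} gives $[\mathcal N_k:\Gamma]\le d$. Thus $\Delta_k$ lies between $\Gamma$ and one of finitely many groups that contain $\Gamma$ with finite index.

A convergent sequence in a Hausdorff space that takes finitely many values is eventually equal to its limit. So $\Delta_k=\Gamma$ for large $k$, which proves Theorem \ref{thm:main}.\qed

\medskip

The infinite cyclic covers are essential to this argument, and it gives no information about convex cocompact groups. In particular we leave the following case of the density problem open.

\begin{question}
For $n\ge4$, is every convex cocompact hyperbolic $n$-manifold a geometric limit of closed hyperbolic manifolds?
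\end{question}

\end{document}
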